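\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\title{Floer homology of unit tangent bundles\\ via Turaev's cobracket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Goldman bracket and the Turaev cobracket smooth the crossings of closed curves on a surface. We prove that, modulo $2$, these two operations give the differential of embedded contact homology for the geodesic flow of every closed, oriented, negatively curved surface. The identification holds at the chain level, respects the length filtration, and uses an explicit change of basis. Hence the Seiberg--Witten and Heegaard Floer homologies of the unit tangent bundle are the homology of a complex built from curves alone.

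As applications, we characterize simple closed curves by holomorphic pairs of pants, and we express the ECH spectral invariants of a geodesic flow through its marked length spectrum.
\end{abstract}

\section{Introduction}

Goldman \cite{Go} and Turaev \cite{Tu} attached two operations to the closed curves on an oriented surface. The bracket smooths the crossings between two curves, the cobracket smooths the crossings of a curve with itself, and together they form a Lie bialgebra. Turaev asked whether the cobracket vanishes only on powers of simple curves. It does not \cite{Ch}, but Chas and Krongold \cite{CK} showed that, on a surface with boundary, the cobracket of the cube of a curve detects simplicity and the cobrackets of higher powers count self-intersections. As they recall, such criteria were motivated by three-dimensional topology and led to string topology \cite{CS}. A broader question lies behind them: what does this bialgebra compute? We show that it computes the Floer homology of a three-manifold.

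Let $\Sigma$ be a closed, connected, oriented surface of negative curvature, and let $Y$ be its unit tangent bundle. Let $C$ be the $\FF$-vector space whose basis consists of the finite sets of nonpower oriented closed geodesics with total homology class zero. Smoothing one crossing in all possible ways defines an operator $\Delta$ on $C$, the sum of the cobracket and the bracket. Each basis element has a degree, given by its crossings and winding numbers (Definition~\ref{deg}). Let $\Delta_1$ be the part of $\Delta$ that lowers the degree by exactly one.

The same sets generate the chain complex of embedded contact homology (ECH) of the geodesic flow, in the torsion classes of $H_1(Y)$. In all other classes ECH vanishes. The ECH differential $\partial_J$ counts holomorphic curves in $\R\times Y$ for a generic almost complex structure $J$.

\begin{main}
The ECH index on $C$ is the difference of degrees. For every generic $J$ there is a linear involution $E$ of $C$, which preserves the degree and does not increase length, such that
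\[
\partial_J=E\,\Delta_1E .
\]
In particular $\Delta_1^2=0$, and with coefficients in $\FF$,
\[
H(C,\Delta_1)\cong ECH(Y)\cong \widehat{HM}{}^{*}(Y)\cong HF^+(-Y).
\]
\end{main}

The involution $E$ only deletes pairs consisting of the two orientations of a simple geodesic that meets nothing else. We work modulo $2$ throughout, and we do not describe the $U$-map.

The analytic part of the proof shows that each crossing accounts for an odd number of holomorphic pairs of pants. We deform the holonomy of the pair of pants through representations in $PSL_2(\R)$, not necessarily discrete, until it is almost reducible. There the Cauchy--Riemann equation has exactly one solution. Other curves also contribute to $\partial_J$, and their counts depend on $J$. We determine them from gluing relations in finite covers.

The link between string topology and holomorphic curves has been expected for about twenty years. Cieliebak and Latschev \cite{CL} outlined a program that identifies the linearized symplectic field theory of a unit cotangent bundle with string topology, using curves with boundary on the zero section. Their notes defer the proofs. For surfaces the program predicts the counts in Proposition~\ref{odd}, and our involution $E$ is the counterpart of their linearization. Open-string counts in this setting appear in \cite{CLMM}. The idea of a complex whose differential smooths crossings, as a model for ECH, is due to Mathews and Schoenfeld \cite{MS}, who related it to sutured Floer homology for discs. For Anosov and pseudo-Anosov flows, Alfieri and Tsang \cite{AT} relate the differential of the sutured Floer complex of an orbit complement to Fried's pairs of pants. They also report on a complex of Zung that counts such pants. Beiner \cite{Be} uses the ECH of Anosov flows to exhibit infinite ECH capacities. The ECH complex itself has been described for flows with a circle or torus symmetry, for instance in \cite{HS,Le,NW}. We know of no earlier determination of its differential for an Anosov flow.

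Section~\ref{complex} sets up the complex of curves. Sections~\ref{pants} and~\ref{others} count holomorphic curves, Section~\ref{proof} proves the Main Theorem, and Section~\ref{applications} contains the applications. Appendix~\ref{ech} states the results on holomorphic curves that we quote, and Appendix~\ref{examples} gives examples.

\section{The complex generated by sets of closed geodesics}\label{complex}

\subsection{Definitions and preliminary results}

Put $\pi=\pi_1(\Sigma)$. A \emph{class} is a non-trivial conjugacy class of $\pi$, which we identify with its oriented closed geodesic. The class $x$ has length $\ell(x)$ and inverse $\bar x$. It is \emph{nonpower} if it is not a proper power.

A \emph{crossing} is a pair of passages of geodesics through one point in linearly independent directions. The number of self-crossings of a nonpower class $x$ is its self-intersection number $s(x)$. Smoothing a self-crossing, respecting orientations, gives its two \emph{loops}. Smoothing a crossing between two geodesics gives their product. In both cases the total length drops strictly.

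Scaling the logarithm of the conformal factor joins a negatively curved metric to a hyperbolic one through negatively curved metrics. So the space of these metrics is connected. Crossings persist along paths of such metrics, and we may therefore prove topological statements using a hyperbolic metric.

\begin{lem}\label{diagram}
Suppose that a nonpower class has a generic representative whose double points have pairwise different sets of loops, each made of two distinct non-trivial classes. Then the self-crossings of its geodesic have exactly the same list of loops.
\end{lem}

\begin{proof}
No terms cancel in the cobracket of this representative. The geodesic has the same cobracket, and it has no more crossings.
\end{proof}

Let $\Lambda$ be the $\FF$-vector space whose basis consists of the finite sets of nonpower classes, including the empty set. It is the exterior algebra on these classes. Let $q_x$ insert $x$ into a set and let $p_x$ remove it; the result is zero if the operation is impossible. These operators commute, except that $p_xq_x+q_xp_x=1$. Also $p_x^2=q_x^2=0$.

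\begin{defi}
Set
\begin{equation}\label{Delta}
\Delta=\sum q_xq_yp_z+\sum q_{xy}\,p_xp_y .
\end{equation}
The first sum is over self-crossings of a class $z$, with loops $x$ and $y$. The second is over crossings of distinct classes $x$ and $y$, with product $xy$. Terms involving a proper power are omitted. The subspace $C\subset\Lambda$ spanned by the null-homologous sets is invariant under $\Delta$. The length of a set is the sum of the lengths of its elements.
\end{defi}

\subsection{Triples and commutators}

A \emph{triple} is a sequence $(x_1,x_2,x_3)$ of non-commuting elements of $\pi$ with $x_1x_2x_3=1$, up to simultaneous conjugation. Use a hyperbolic metric to embed $\pi$ in $G=PSL_2(\R)$. The triple is \emph{balanced} if the lifts of the $x_j$ to $SL_2(\R)$ with positive trace have product $+1$. The next lemma is elementary hyperbolic geometry; see \cite{ChKa} for a related description of the terms of the cobracket.

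\begin{lem}\label{triples}
Every crossing determines a balanced triple, and every balanced triple is of one of two kinds.
\begin{enumerate}
\item[(1)] The axes cross pairwise, and the lengths satisfy the strict triangle inequalities. The cover with group $\langle x_1,x_2\rangle$ is a one-holed torus, in which the three classes are simple and cross pairwise once. If $x_1,x_2$ are distinct nonpower classes, these triples correspond bijectively to their crossings, with product $\bar x_3$.
\item[(2)] After a cyclic permutation, $\ell(x_1)>\ell(x_2)+\ell(x_3)$. The cover is a pair of pants. If $x_1$ is a nonpower class, these triples correspond bijectively to its self-crossings with an ordering of the loops, which are $\bar x_3$ and $\bar x_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x,y\in SL_2(\R)$ have traces $2\cosh a$ and $2\cosh b$, with $a,b>0$. Then
\begin{equation}\label{trace}
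\begin{aligned}
\tfrac12\tr(xy)&=\cosh a\cosh b+\kappa\sinh a\sinh b,\\
\tr[x,y]-2&=4(\kappa^2-1)\sinh^2a\,\sinh^2b .
\end{aligned}
\end{equation}
Here $\kappa=\cos\theta$ if the axes cross at angle $\theta$. If they are at distance $d$, then $\kappa=\pm\cosh d$, with the plus sign when both cross their common perpendicular in the same direction. Non-commuting elements of $\pi$ generate a free group. Its cover is a one-holed torus if $|\kappa|<1$, in which case $\tr[x,y]<-2$, and a pair of pants if $|\kappa|>1$; see \cite{Go2}.

Write a balanced triple as $(x,y,(xy)^{-1})$ with $xy$ longest. Then $\kappa>-1$ by \eqref{trace}. If $\kappa<1$, the triangle inequalities hold, so \eqref{trace} shows that all three pairs of axes cross. This gives (1). Conversely, crossing axes give $\tr(xy)>0$.

Suppose that $\kappa>1$, so that $\ell(xy)>\ell(x)+\ell(y)$. Write $x=r_1r$ and $y=rr_2$, where $r$ is the reflection in the common perpendicular $m$ of the axes and $r_1,r_2$ are reflections. The mirrors of $r_1$ and $r_2$ lie on opposite sides of $m$. So the axis of $xy=r_1r_2$ meets $m$ at a point $o$ between them. The points $y^{-1}o=r_2o$, $o$ and $xo=r_1o$ lie on that axis in this order. Thus $o$ projects to a self-crossing with loops $x$ and $y$. The triple determines this crossing, because $o$ is the intersection of the axes of $xy$ and $yx$.

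Conversely, at a self-crossing we can write $x=A_1R$ and $y=R^{-1}A_2$. Here the $A_i$ are positive diagonal matrices and $R$ is a rotation of positive trace. All of $x$, $y$, $xy$ then have positive trace. In variable curvature, the stated inequalities follow because smoothing shortens.
\end{proof}

Call a subgroup $P\subset\pi$ a \emph{commutator group} of $z\in\pi$ if its cover is a pair of pants and $z=[x,g]$ for some basis $x,g$ of $P$. By Nielsen's theorem, all commutators of bases are conjugate up to inversion. In the pair of pants, $z$ is the projection of a trefoil with one hole in each of its three bigons. By Lemma~\ref{diagram} it has exactly three crossings there. Their loops are $\{a,\bar a\}$, $\{b,\bar b\}$ and $\{c,\bar c\}$, where $a,b,c$ are the boundary curves.

\begin{lem}\label{commutator}
Let $z$ and $x$ be nonpower classes. Each self-crossing of $z$ with loops $\{x,\bar x\}$ is one of the three crossings of exactly one commutator group of $z$.
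\end{lem}

\begin{proof}
The crossing gives a factorization $z=x\cdot gx^{-1}g^{-1}$. The element $g$ is determined up to right multiplication by $\langle x\rangle$, so $P=\langle x,g\rangle$ is determined. The crossing lifts to the cover of $P$. This cover is not a one-holed torus, since the commutator is simple there. Conversely, each of the three crossings of a commutator group has such a factorization with $x,g$ a basis of that group.
\end{proof}

\subsection{The degree}

\begin{defi}\label{deg}
Let $D$ be a null-homologous generic collection of oriented closed curves with $n(D)$ double points. Smooth all double points, and let $R$ range over the complementary regions. Let $\nu(R)\in\mathbb Q$ be the numbers that increase by one from the right to the left of each curve and satisfy $\sum_R\chi(R)\nu(R)=0$. Set
\[
\deg D=n(D)-\sum_R\chi(R)\,\nu(R)^2 .
\]
For a basis element $\alpha$ of $C$, set $\deg\alpha=\deg D$, where $D$ is generic and $C^1$-close to the geodesics of $\alpha$.
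\end{defi}

Up to normalization this is Arnold's invariant $J^+$, written as in Viro's formula \cite{Vi,LP}. Tangent vectors lift $D$ to a link in $Y$. This link is rationally null-homologous, and we frame it by the direction $\tau$ of the fibers. Let $\slk(D)$ be its rational linking number with its push-off, where $Y$ has the contact orientation. The same definition applies to a null-homologous sum $\beta$ of nonpower classes with positive multiplicities. Write $i(x,\beta)$ for the number of crossings of $x$ with $\beta$, counted with these multiplicities.

\begin{lem}\label{degree}
\begin{enumerate}
\item[(1)] For every nonpower class $x$,
\[
\slk(\beta+x+\bar x)=\slk(\beta)+i(x,\beta)+2s(x).
\]
\item[(2)] $\deg D=\slk(D)$. In particular $\deg\alpha$ depends neither on $D$ nor on the metric.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The unit vectors along $x$ that point to its left form an annulus whose interior is transverse to the geodesic flow. Orient it so that the intersections with orbits are positive. By Stokes' theorem its boundary is $x+\bar x$, and it induces the framing $\tau$. Push these two orbits away from the annulus. The intersection number of the annulus with a pushed-off orbit is then the number of times that the orbit crosses $x$ from right to left. This is $i(x,\beta)/2$ for $\beta$, and $2s(x)$ for $x+\bar x$. Now expand $\slk$ bilinearly.

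(2) First let $D$ be embedded. On each region $R$ choose a unit vector field that equals the tangent of $D$ along $\partial R$ and has one singular point $o_R$, necessarily of index $\chi(R)$. Add the graphs of these fields with weights $\nu(R)$. Add also the vertical chain over a $1$-chain with boundary $\sum\chi(R)\nu(R)\,o_R$. The result is a $2$-chain bounded by the lift of $D$. The push-off meets only the vertical part, so $\slk(D)=\sigma\sum\chi(R)\nu(R)^2$ for a universal sign $\sigma$.

Smoothing a double point changes the framed link in a standard way inside a ball. It therefore lowers $\slk$ by a universal constant $c$, and in general
\[
\slk(D)=c\,n(D)+\sigma\sum_R\chi(R)\nu(R)^2 .
\]
Pushing two oppositely directed strands across each other does not change the framed link. It raises $n(D)$ by $2$, and it raises the sum by $(k-1)^2+(k+1)^2-2k^2=2$, where $k$ is the value of $\nu$ beside the strands. So $\sigma=-c$. For parallel copies of $x$ and $\bar x$, we have $n=4s(x)$ and the sum is $2s(x)$. Part (1) gives $c=1$.
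\end{proof}

\section{Each crossing has an odd number of holomorphic pants}\label{pants}

We use the notation of Appendix~\ref{ech}. Unless we say otherwise, $J$ is generic. The \emph{holonomy} of a curve in $\R\times Y$ is the homomorphism that it induces to $\pi$.

\subsection{Curves of Euler characteristic $-1$}

Every holomorphic curve has index $-\chi$. There are no planes, because no orbit is contractible. Every cylinder covers a trivial cylinder $\R\times x$. Otherwise it would cover a somewhere injective cylinder of index zero that is not invariant under translation, and $J$ is generic.

Consider curves with $\chi=-1$ and non-abelian holonomy. They are somewhere injective, since they cannot cover a cylinder, and so they are regular. They cannot break or acquire nodes, since this would produce a plane or a non-trivial cylinder. Thus each homotopy class of maps to $\Sigma$, with given signs of the ends, contains finitely many of them modulo translation. Let $N\in\FF$ be their number. We write $(\alpha\mid\beta)$ for a class with positive ends $\alpha$ and negative ends $\beta$. The crossing or subgroup that specifies the class will be clear from the context.

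\begin{lem}\label{list}
For every admissible $J$, a holomorphic curve with $\chi=-1$ and non-abelian holonomy belongs to one of the following classes:
\begin{enumerate}
\item[(a)] $(z\mid x,y)$, $(z,\bar x\mid y)$, $(z,\bar y\mid x)$ or $(z,\bar x,\bar y\mid\emptyset)$, for a self-crossing of $z$ with loops $x,y$;
\item[(b)] $(x,y\mid xy)$ or $(x,y,z\mid\emptyset)$, for a triple $(x,y,z)$ of the first kind;
\item[(c)] a once-punctured torus $(z\mid\emptyset)$, for a commutator group of $z$.
\end{enumerate}
A curve with $\chi=-1$ and abelian holonomy is a pair of pants with an end at a proper power.
\end{lem}

\begin{proof}
Deform the metric to a hyperbolic one, so that $Y=\pi\backslash G$. A map to $Y$ pulls the Maurer--Cartan form back to a flat connection on the trivial $SL_2(\R)$-bundle. Its holonomy around a closed orbit has positive trace. So a pair of pants has a balanced triple, and a punctured torus has a commutator of positive trace. By Nielsen's theorem, the class of a torus with end $z$ is determined by the image of its holonomy.

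By Stokes' theorem, the total length of the positive ends is at least that of the negative ends. Lemma~\ref{triples} leaves only the signs listed. For the last statement, a torus with abelian holonomy would have a contractible end. Also, three non-zero integers with sum zero cannot all be $\pm1$.
\end{proof}

\subsection{The bracket and the cobracket}

\begin{prop}\label{odd}
We have $N(z\mid x,y)=1$ for every self-crossing, and $N(x,y\mid xy)=1$ for every triple of the first kind. These classes contain a holomorphic curve for every admissible $J$, generic or not.
\end{prop}

\begin{proof}
Let $S$ be the thrice-punctured sphere, with a metric that is cylindrical on the ends. On each end use a holomorphic coordinate $s+it$, where $s\ge0$ and $t\in\R/\Z$. Let $S_0$ be the compact part. Let $(x_1,x_2,x_3)$ be the triple, $\ell_j$ the lengths, and $e_j=\pm1$ the signs of the ends. We arrange that $e_1=1$ and $e_3=-1$, and we set
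\[
\eps=e_1\ell_1+e_2\ell_2+e_3\ell_3>0 .
\]
By Lemma~\ref{triples}:
\begin{equation}\label{flip}
\text{changing any of the positive signs to $-1$ makes this sum negative.}
\end{equation}
We regard a curve as an equivariant map $u=(a,f)$ from the universal cover of $S$ to the symplectization of the unit tangent bundle of $\widetilde\Sigma$. We allow the restriction of $J$ to $\xi$ to depend on the point of $S_0$.

\medskip\noindent\emph{Step 1: the deformation.}
On $G$, the contact form $\lambda$ and a complex-valued left-invariant $1$-form $\omega$ form a coframe with
\begin{equation}\label{MC}
d\lambda=\tfrac i2\,\omega\wedge\bar\omega,\qquad d\omega=\lambda\wedge\bar\omega .
\end{equation}
Let $\mu\colon S\to\mathbb C$ be a $C^1$-small function supported in $S_0$. Let $J_\mu$ be the left-invariant structure, depending on the point of $S$, for which $\omega-\mu\bar\omega$ is complex linear on $\xi$.

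In a first stage, we deform the metric to a hyperbolic one and $J$ to $J_\mu$. In a second stage, we keep $J_\mu$, $\ell_1$ and $\ell_2$ fixed and move the axes of $x_1$ and $x_2$. We let the parameter $\kappa$ of \eqref{trace} increase towards $1$ if $e_2=1$, and towards $-1$ if $e_2=-1$. Then $\ell_3$ increases and $\eps$ decreases to $0$. The holonomy $\rho$ need not remain discrete. As long as $\eps>0$, it is irreducible and \eqref{flip} holds.

In the second stage, an end of a curve is a half-cylinder in $\R\times\langle x_j\rangle\backslash G$. The manifold $\langle x_j\rangle\backslash G$ covers the unit tangent bundle of a closed hyperbolic surface, which can be chosen to vary continuously with $\ell_j$. Hence the results (A3) apply to the ends in both stages.

\medskip\noindent\emph{Step 2: transversality.}
At each parameter the linearized operator is Fredholm of index $1$. The $\xi$-component of $du$ solves a linear elliptic system and has area $\eps>0$. So it is non-zero on an open subset $U$ of $S_0$.

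Consider an element of the cokernel of the universal operator, in which $J$ is also allowed to vary. Varying $J$ at points of $U$ shows that the $\xi$-component of this element vanishes on $U$. Now test it against sections $v$ of $\xi$ supported in $U$. The remaining component of the linearization at $v$ is, up to rotation, the $1$-form $d\lambda(v,df)$. At each point of $U$ this depends isomorphically on $v$. So the element vanishes on $U$, and hence everywhere by unique continuation.

In the second stage this argument needs only variations of $\mu$. For generic choices, therefore, the junction of the two stages is regular, and the parametrized moduli spaces modulo translation are $1$-manifolds.

\medskip\noindent\emph{Step 3: compactness.}
The Hofer energy of a solution is at most $\ell_1+\ell_2$. If the gradients were unbounded, rescaling would give a non-constant plane of finite energy. This plane would project to the symplectization of a closed unit tangent bundle and produce a contractible orbit, by (A3). So the gradients are bounded on $S$, \emph{uniformly as $\eps\to0$}.

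Now take solutions $u_k$ whose parameters converge to one with $\eps>0$. The elements $x_1$ and $x_2$ move the image of a base point a bounded distance, and their axes have no common endpoint. So that image stays bounded. After translation, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $u$ of finite energy with the limiting holonomy. Its $j$th end is asymptotic to the axis of $x_j$, with some sign $e_j'$.

On the $j$th end, the integral of $u_k^*\lambda$ over $\{s\}\times\R/\Z$ increases with $s$ to $e_j\ell_j$. Hence $e'_j\le e_j$. Since $\sum e_j'\ell_j=\int u^*d\lambda\ge0$, statement \eqref{flip} gives $e_j'=e_j$. Thus no $d\lambda$-area escapes along the ends, and $u_k\to u$ in the moduli space by (A3).

It follows that the number of solutions modulo $2$ is the same at all regular parameters. By Sard's theorem, there are regular parameters with arbitrarily small $\eps$.

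\medskip\noindent\emph{Step 4: there is exactly one solution when $\eps$ is small.}
The Cauchy--Riemann equation for $J_\mu$ says that $f^*\lambda={*da}$, and that $\psi=f^*\omega$ has the form $\varphi+\mu\bar\varphi$ for a $(1,0)$-form $\varphi$ on $S$. By \eqref{MC},
\begin{equation}\label{system}
d{*da}=\tfrac i2\,\psi\wedge\bar\psi,\qquad d\psi={*da}\wedge\bar\psi .
\end{equation}
Moreover $\varphi\in W^{1,2}$, and $da\to e_j\ell_j\,ds$ along the $j$th end.

Conversely, take a solution of \eqref{system} with these properties. It is smooth and $\varphi$ tends to $0$ along the ends, by elliptic estimates. The pair $({*da},\psi)$ is a flat connection, and its developing map gives a holomorphic curve. Along the $j$th end the connection converges to that of a geodesic segment of length $\ell_j$. So the holonomy around this end has trace $2\cosh(\ell_j/2)$, and the curve has finite energy and is asymptotic to the corresponding axis.

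These three traces determine an irreducible representation up to conjugation in $GL_2(\R)$ \cite{Go2}. Thus the holonomy is $G$-conjugate to exactly one of $\rho$ and its mirror image. Replacing $\varphi$ by $-\varphi$ conjugates the connection by $\operatorname{diag}(1,-1)$, and so exchanges the two cases. The centralizer of $\rho$ in $G$ is trivial. Hence curves with holonomy $\rho$, modulo translation, correspond bijectively to solutions $(da,\varphi)$ modulo the sign of $\varphi$.

For the limiting lengths, where $\eps=0$, let $a_0$ be the harmonic function on $S$ with $da_0\to e_j\ell_j\,ds$. For a $2$-form $h\in L^1\cap L^4$, let $\mathcal Gh$ solve $d{*d}\mathcal Gh=h$, with bounded gradient and with zero flux through the first two ends. The gradient of the corresponding Green function is $O(1+1/\mathrm{dist})$, so
\[
\|d\mathcal Gh\|_\infty\le \mathrm{const}\cdot(\|h\|_1+\|h\|_4).
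\]
The first equation of \eqref{system} says that $a=a_0+\mathcal G(\frac i2\psi\wedge\bar\psi)$ up to a constant, with $\eps=\frac i2\int\psi\wedge\bar\psi$. Since $W^{1,2}\subset L^8$, the second equation becomes
\begin{equation}\label{cubic}
D_\mu\varphi+Q(\varphi)=0,\qquad D_\mu\varphi=d\psi-{*da_0}\wedge\bar\psi,
\end{equation}
where $Q\colon W^{1,2}\to L^2$ is a bounded homogeneous cubic map.

The operator $D_0$ is a Cauchy--Riemann operator on the canonical bundle of $S$. In the trivializations $ds+i\,dt$, its asymptotic operators are nondegenerate with Conley--Zehnder index zero, and the relative Chern number is $1$. So its index is $\chi(S)+2=1$.

An element of the cokernel of $D_0$ is a function $\eta\in W^{1,2}$ that satisfies
\[
\eta_{\bar\zeta}=-i\,(a_0)_{\bar\zeta}\,\bar\eta
\]
in each holomorphic coordinate $\zeta$. Differentiate this equation and use that $a_0$ is harmonic. We get $\eta_{\zeta\bar\zeta}=|(a_0)_\zeta|^2\eta$. Integration by parts gives $\int(|d\eta|^2+|da_0|^2|\eta|^2)=0$, so $\eta=0$. Thus $D_0$ is onto with one-dimensional kernel. The same holds for $D_\mu$ when $\mu$ is small.

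By the implicit function theorem, the solutions of \eqref{cubic} near $0$ form a smooth curve $\varphi_r=r\varphi'+O(r^3)$, with $\varphi'\ne0$ and $\varphi_{-r}=-\varphi_r$. Along it $\eps=cr^2+O(r^4)$ with $c>0$. So each small $\eps>0$ occurs for exactly one pair $\pm\varphi_r$.

There are no other solutions for small $\eps$. Indeed, $\|\varphi\|_2=O(\sqrt\eps)$, and $da$ is uniformly bounded by Step 3. The second equation of \eqref{system} and the elliptic estimate then give $\|\varphi\|_{W^{1,2}}=O(\sqrt\eps)$.

This proves $N=1$. For an arbitrary admissible $J$, approximate it by generic structures and apply Step 3.
\end{proof}

\section{One function counts all the other curves}\label{others}

\begin{prop}\label{w}
For each generic $J$ there is a function $w$ from classes to $\FF$, with $w(\bar x)=w(x)$, such that the following hold.
\begin{enumerate}
\item[(1)] Suppose that a self-crossing of $z$ has loops $x,y$, and that $x$ is a boundary curve of the pair of pants with group $\langle x,y\rangle$. Then $N(z,\bar x\mid y)=w(x)$.
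\item[(2)] If $y$ is a boundary curve as well, then $N(z,\bar x,\bar y\mid\emptyset)=w(x)w(y)$.
\item[(3)] For a triple of the first kind, $N(x,y,z\mid\emptyset)=w(x)+w(y)+w(z)$.
\item[(4)] For a commutator group of $z$ with boundary curves $a,b,c$, we have $N(z\mid\emptyset)=w(a)+w(b)+w(c)$.
\end{enumerate}
\end{prop}

We derive these formulas in auxiliary surfaces $F$. Each is compact, has geodesic boundary, and is locally isometrically immersed in $\Sigma$. Hence it is the convex core of a subgroup of $\pi$. Classes, crossings and loops are taken in $F$, and the numbers $N$ are those of the projected classes.

An immersed pair of pants can be attached on either side of any closed geodesic $x$. To see this, take an element whose axis lies far from that of $x$ on the given side. By \eqref{trace}, it forms a boundary triple with $x$, after inverting it if necessary.

Let $\alpha,\beta$ be disjoint sets of nonpower classes of $F$, with $|\alpha|+|\beta|=4$ or $|\alpha|=|\beta|=1$. A \emph{breaking} is a connected two-level configuration with positive ends $\alpha$ and negative ends $\beta$. It consists of an upper and a lower class from Lemma~\ref{list}, together with trivial cylinders. When there are four ends, both classes are pairs of pants, and each carries two of the four ends.

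\begin{lem}\label{relation}
Suppose that every possible upper class leaves a set of distinct nonpower classes between the two levels. Then the sum of $N(\text{upper})\,N(\text{lower})$ over all breakings is zero.
\end{lem}

\begin{proof}
By Scott's theorem \cite{Sc}, $F$ embeds in a finite cover of $\Sigma$. Distinct nonpower classes of $F$ remain distinct and nonpower in this cover, and they acquire no new crossings. For the pulled-back structure, curves with $\chi=-1$ and non-abelian holonomy are regular and there are no non-trivial cylinders. By compactness, a nearby generic structure has the same numbers $N$ in the finitely many classes involved. We work with such a structure.

Connected curves with $\chi=-2$ and ends $\alpha,\beta$ are somewhere injective. Modulo translation they form a $1$-manifold. Consider a limit building. If it had a node, its non-constant components would have total Euler characteristic at least zero. They would all be trivial cylinders, contrary to $\alpha\cap\beta=\emptyset$. So each end of the $1$-manifold converges to a building with two non-trivial components, each with $\chi=-1$.

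The upper component has non-abelian holonomy. Otherwise its positive ends would be a single nonpower class $c$, or the pair $c,\bar c$. The first case is excluded by length, and in the second the third end would be contractible. The lower component has only nonpower ends by hypothesis, so its holonomy is non-abelian too. Thus the building belongs to a breaking. By (A4), each such building accounts for an odd number of ends.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{w}]
In each case we list the breakings by Lemma~\ref{list}, and we use Proposition~\ref{odd} without comment. The hypothesis of Lemma~\ref{relation} can be read off from the lists.

\medskip\noindent\emph{Part (1).}
Let $P$ be the pair of pants. The pair $x,y$ is a basis of its group. After conjugating by a power of $x$, we therefore have $y=x^kb$ with $k\in\Z$, where $b$ is a boundary curve and $xb$ is a figure eight with loops $x,b$. If $k<0$, then $xy$ is a boundary curve or a loop of $y$, and it is not the longest element of the triple. So $k\ge0$. By Lemma~\ref{diagram}, the crossings of $z=x^{k+1}b$ in $P$ have loops
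\[
\{x^j,\;x^{k+1-j}b\},\qquad 1\le j\le k+1 .
\]
Exactly one of them has $y$ as a loop.

First take two pairs of pants $P_1,P_2$ on opposite sides of $x$, with figure eights $z_i=xy_i$, so that $k=0$ in both. In $F=P_1\cup P_2$, let $Z$ be the chain of three lobes $y_1,x,y_2$. Its two crossings have loops $\{y_1,z_2\}$ and $\{y_2,z_1\}$. Take $\alpha=\{Z,\bar x\}$ and $\beta=\{y_1,y_2\}$.

The two smoothings of $Z$ contribute $N(z_2,\bar x\mid y_2)$ and $N(z_1,\bar x\mid y_1)$. In every other breaking, the upper class is a product $(Z,\bar x\mid u)$ and the lower class is $(u\mid y_1,y_2)$. Here $u$ is nonpower, being homologous to $y_1+y_2$. These breakings contribute the coefficient of $y_1\wedge y_2$ in the cobracket of $[Z,\bar x]$. This cobracket vanishes by the compatibility axiom of the Lie bialgebra, since $x$ is simple and crosses none of the loops of $Z$. Hence
\[
N(z_1,\bar x\mid y_1)=N(z_2,\bar x\mid y_2).
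\]
Any figure eight on the left of $x$ can be compared in this way with any figure eight on its right. So all these numbers have a common value, which we call $w(x)$.

Now let $z_1=xy_1$ lie in $P_1$, with $k$ arbitrary. Attach $P_2$ on the other side of $x$, with a figure eight $z_2=\bar xy_2$. Take $\alpha=\{z_1,z_2\}$ and $\beta=\{y_1,y_2\}$. The curves $z_1$ and $z_2$ are disjoint, and neither is inverse to a loop of the other. So there are just two breakings:
\[
(z_1\mid x,y_1)\ \text{over}\ (z_2,x\mid y_2),\qquad
(z_2\mid \bar x,y_2)\ \text{over}\ (z_1,\bar x\mid y_1).
\]
Thus $N(z_1,\bar x\mid y_1)=w(\bar x)$. The case $k=0$ gives $w(x)=w(\bar x)$, and (1) follows.

\medskip
We record a consequence. Suppose that $u$ has a representative in $F$ with a single double point, whose loops $c$ and $v$ do not commute. Then $u$ lies in an embedded pair of pants having $c$ and $v$ as boundary curves, so it does not cross $c$. Therefore
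\begin{equation}\label{kink}
\text{there is exactly one class $(u,\bar c\mid v)$, and its count is $w(c)$.}
\end{equation}
Given an arc from a curve to a boundary component $v$ of $F$, we can pull the curve along the arc and around $v$, creating one new double point. We call this \emph{adding a kink}. It orients $v$.

\medskip\noindent\emph{Part (2).}
Attach a pair of pants along $y$, containing a figure eight $z'$ with loops $\bar y$ and $v$. Take $\alpha=\{z,\bar x,z'\}$ and $\beta=\{v\}$. These curves are pairwise disjoint, and the only breakings are
\[
(z'\mid \bar y,v)\ \text{over}\ (z,\bar x,\bar y\mid\emptyset),\qquad
(z,\bar x\mid y)\ \text{over}\ (z',y\mid v).
\]
Their contributions are $N(z,\bar x,\bar y\mid\emptyset)$ and $w(x)w(y)$.

\medskip\noindent\emph{Part (3).}
Attach a pair of pants to the one-holed torus, and let $v$ be one of the new boundary components. Add a kink around $v$ to $z$, along an arc that misses $x$ and $y$. The resulting curve $z'$ has one self-crossing, with loops $z$ and $v$, and it crosses each of $x$ and $y$ once. Take $\alpha=\{x,y,z'\}$ and $\beta=\{v\}$. There are four possible upper classes.
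\begin{itemize}
\item The class $(z'\mid z,v)$ contributes $N(x,y,z\mid\emptyset)$.
\item The class $(x,y\mid\bar z)$ contributes $w(z)$, by \eqref{kink}.
\item The product of $x$ and $z'$ has one double point, with loops $\bar y$ and $v$. It contributes $w(y)$, by \eqref{kink}.
\item Likewise, the product of $y$ and $z'$ contributes $w(x)$.
\end{itemize}

\noindent\emph{Part (4).}
Attach a pair of pants along $a$, and let $v$ be one of the new boundary components. Add a kink around $v$ to the trefoil $z$, along an arc that starts in the bigon containing $a$. Call the result $Z$, and take $\alpha=\{Z\}$ and $\beta=\{v\}$. By Lemma~\ref{diagram}, $Z$ has four crossings.

Smoothing the kink gives $\{z,v\}$. Since $v$ does not cross $z$, and $\bar v$ is not a loop of $z$, the lower class must be a torus with end $z$. By Lemma~\ref{commutator} it is the given one, and it contributes $N(z\mid\emptyset)$.

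Each of the other three smoothings gives the two orientations of one of $a,b,c$, with a kink added to one of them. By \eqref{kink}, they contribute $w(a)$, $w(b)$ and $w(c)$.
\end{proof}

\section{Reformulation of the ECH differential}\label{proof}

For a simple geodesic $x$, define $\Pi_x\alpha=\alpha\setminus\{x,\bar x\}$ if $\alpha$ contains $x$ and $\bar x$ and no element of $\alpha$ crosses $x$. Otherwise set $\Pi_x\alpha=0$. These operators commute and have square zero. By Lemma~\ref{degree} they preserve the degree. Hence
\[
E=\prod\bigl(1+w(x)\,\Pi_x\bigr),
\]
where the product is over unoriented simple geodesics, is an involution of $C$. It preserves the degree and does not increase length.

\begin{proof}[Proof of the Main Theorem]
By (A1) and Lemma~\ref{degree}, the ECH index from $\alpha$ to $\beta$ is $\deg\alpha-\deg\beta$. By (A2), a current of index one consists of a connected curve with $\chi=-1$ and trivial cylinders. Its ends are nonpower, so the curve appears in Lemma~\ref{list}. Therefore $\partial_J$ is the part of degree $-1$ of
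\[
\mathcal D=\sum N(\alpha_+\mid\beta_-)\prod_{y\in\beta_-}q_y\prod_{x\in\alpha_+}p_x ,
\]
where the sum is over the classes of Lemma~\ref{list} with nonpower ends.

Let $\widetilde E=\prod(1+w(x)p_xp_{\bar x})$, where the product is over all unoriented nonpower geodesics. Then $\widetilde E^2=1$, the operator $\widetilde E$ commutes with each $p_x$, and $\widetilde Eq_x\widetilde E=q_x+w(x)p_{\bar x}$. Conjugate \eqref{Delta} and move each $q$ to the left. We obtain
\begin{equation}\label{conj}
\begin{aligned}
\widetilde E\Delta\widetilde E=\Delta
&+\sum\Bigl(w(x)\,q_yp_{\bar x}+w(y)\,q_xp_{\bar y}+w(x)w(y)\,p_{\bar x}p_{\bar y}\Bigr)p_z\\
&+\sum\bigl(w(x)+w(y)+w(z)\bigr)p_xp_yp_z+\sum w(x)\,p_z .
\end{aligned}
\end{equation}
The first sum is over self-crossings of $z$ with loops $x,y$. The second is over triples of the first kind, up to relabelling; each arises from three crossings. The third is over self-crossings of $z$ with loops $\{x,\bar x\}$, and comes from $p_{\bar x}q_{\bar x}=q_{\bar x}p_{\bar x}+1$. All classes here are nonpower.

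Fix basis elements $\alpha,\beta$ of $C$ with $\deg\alpha-\deg\beta=1$. We compare the coefficients of $\beta$ in $\mathcal D\alpha$ and in $\widetilde E\Delta\widetilde E\alpha$, class by class. The terms of $\Delta$ agree by Proposition~\ref{odd}. The second sum agrees by Proposition~\ref{w}(3).

Suppose that a class $(z,\bar x\mid y)$ leads from $\alpha$ to $\beta$. By Proposition~\ref{odd}, there is a holomorphic curve in the class $(z\mid x,y)$. Together with trivial cylinders, it is a non-trivial current from $\alpha$ to the orbit set $\beta+x+\bar x$. By (A2) and Lemma~\ref{degree},
\[
1=\deg\alpha-\deg\beta\ \ge\ 1+i(x,\beta)+2s(x).
\]
So $x$ is simple. Its lift to the pair of pants with group $\langle x,y\rangle$ is then a boundary curve, and Proposition~\ref{w}(1) applies. For a class $(z,\bar x,\bar y\mid\emptyset)$, use the orbit set $\beta+x+\bar x+y+\bar y$. The same argument shows that $x$ and $y$ are both simple, and Proposition~\ref{w}(2) applies. Thus the first sum agrees.

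Finally, suppose that $\alpha=\beta\cup\{z\}$. Let $a$ be a boundary curve of a commutator group of $z$. There is a holomorphic curve in the class $(z\mid a,\bar a)$. If $a$ were a proper power, the resulting current from $\alpha$ to $\beta+a+\bar a$ would have index at least $2$, by (A2). Lemma~\ref{degree} would then give $\deg\alpha-\deg\beta\ge2$. So all these boundary curves are nonpower. By Lemma~\ref{commutator} and Proposition~\ref{w}(4), the tori with end $z$ contribute exactly the third sum.

Hence $\partial_J$ is the part of degree $-1$ of $\widetilde E\Delta\widetilde E$ on $C$. Every term of $\Delta$ lowers the degree by at least one, by Proposition~\ref{odd} and (A2). By Lemma~\ref{degree}, no term of $\widetilde E$ raises the degree, and its part of degree zero is $E$. So $\partial_J=E\Delta_1E$. The remaining statements follow from $\partial_J^2=0$ and (A5).
\end{proof}

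\section{Simple curves and the length spectrum}\label{applications}

The first application is a holomorphic counterpart, on closed surfaces, of the theorem of Chas and Krongold. No powers are needed.

\begin{cor}
Let $x$ be a nonpower class and let $J$ be any admissible almost complex structure. Consider the holomorphic pairs of pants whose only positive end is $x$. Their projections to $\Sigma$ form exactly $s(x)$ homotopy classes, up to relabelling the ends. In particular, $x$ is simple if and only if there is no such curve. Moreover, the ECH index from $\{x,\bar x\}$ to the empty set is $2s(x)$.
\end{cor}

\begin{proof}
Such a curve has non-abelian holonomy, since otherwise its negative ends would be longer than $x$. By Lemmas~\ref{triples} and~\ref{list}, its class is that of a self-crossing. Every self-crossing occurs, by Proposition~\ref{odd}. The last statement is Lemma~\ref{degree}(1).
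\end{proof}

The complex $(C,\Delta_1)$ does not depend on the metric, and the mapping class group acts on it by permuting the basis. It splits according to the class in $H_1(Y)$. For $0\ne\sigma\in H(C,\Delta_1)$, set
\[
c(\sigma)=\min_{[\alpha_1+\dots+\alpha_m]=\sigma}\ \max_j\,\ell(\alpha_j).
\]
The metric enters this formula only through its marked length spectrum.

\begin{cor}
For every negatively curved metric, $c(\sigma)$ is the ECH spectral invariant of the class $E\sigma$. Let $\sigma_k$ be non-zero homogeneous classes in a fixed summand, with $\deg\sigma_k\to\infty$. Then
\[
\lim_{k\to\infty}\frac{c(\sigma_k)^2}{\deg\sigma_k}=2\pi\operatorname{Area}(\Sigma).
\]
\end{cor}

\begin{proof}
The involution $E$ is an isomorphism of complexes filtered by length. Apply (A6), noting that $\int_Y\lambda\wedge d\lambda=2\pi\operatorname{Area}(\Sigma)$.
\end{proof}

\appendix

\section{Embedded contact homology}\label{ech}

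Let $\lambda$ be the Liouville form on $Y$ and let $\xi=\ker\lambda$. The Reeb flow is the geodesic flow, and its closed orbits are the classes. The vertical direction $\tau$ trivializes $\xi$. Every orbit is positive hyperbolic, with Conley--Zehnder index zero relative to $\tau$.

An almost complex structure on $\R\times Y$ is \emph{admissible} if it is invariant under translation, sends $\partial_a$ to the Reeb field, and preserves $\xi$ compatibly with $d\lambda$. \emph{Generic} has the meaning of \cite{Hu,HT}. It includes that somewhere injective curves are regular, and that those of index at most two are immersed. We use the following results.

\begin{enumerate}
\item[(A1)] \cite[\S3]{Hu} An orbit set is a finite sum of embedded orbits with positive multiplicities. As all orbits are hyperbolic, the ECH generators are the orbit sets with all multiplicities one. The Chern and Conley--Zehnder terms of the indices vanish for $\tau$. So the Fredholm index is $-\chi$, and the ECH index $I$ is the relative self-intersection number $Q_\tau$. For homologous orbit sets $\alpha,\beta$ in a torsion class, this gives $I=\slk(\alpha)-\slk(\beta)$. The differential counts currents with $I=1$ modulo translation, and $\partial_J^2=0$ \cite{HT}.

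\item[(A2)] \cite[Proposition 3.7 and \S3.9]{Hu} For generic $J$, a holomorphic current between arbitrary orbit sets has $I\ge0$, with equality only for unions of trivial cylinders. If $I=1$, it consists of trivial cylinders and one connected embedded curve of Fredholm index one. The ends of this curve at positive hyperbolic orbits have multiplicity one.

\item[(A3)] Consider symplectizations of closed manifolds with nondegenerate contact forms. A non-constant plane of finite energy produces a contractible closed orbit \cite{Ho}. A non-removable end of finite energy converges exponentially to a closed orbit \cite{HWZ1}. Cylinders with bounded energy, small $d\lambda$-area and action bounded away from zero stay uniformly close to an orbit, away from their boundary \cite{HWZ2}. Sequences of curves with bounded energy and topology subconverge to holomorphic buildings \cite{BEHWZ}. When there is no breaking or node, this is convergence in the moduli space. See \cite{We} for a unified account, including families of data and the Fredholm theory.

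\item[(A4)] \cite[Part I, Theorem 1.13]{HT} Let $J$ be generic. Let $u_+$ and $u_-$ each consist of a somewhere injective curve of index one and trivial cylinders. Suppose that the negative ends of $u_+$ and the positive ends of $u_-$ form the same set of distinct embedded hyperbolic orbits. Then the signed number of ends of the index two moduli space that converge to $(u_+,u_-)$ is $\pm1$.

\item[(A5)] For $\Gamma\in H_1(Y)$, the group $ECH(Y,\Gamma)$ is isomorphic to the monopole Floer cohomology of the spin$^c$ structure $\mathfrak s_\xi+PD(\Gamma)$ \cite{Ta}. Hence it is isomorphic to the corresponding summand of $HF^+(-Y)$ \cite{KLT}. The class $\Gamma$ is torsion exactly when it projects to zero in $H_1(\Sigma)$. Otherwise the Chern class $2PD(\Gamma)$ is non-zero on some embedded vertical torus, and these groups vanish by the adjunction inequality \cite[\S41]{KM}.

\item[(A6)] \cite[Theorem 1.3]{CHR} Let $\Gamma$ be torsion, and let $\sigma_k\in ECH(Y,\Gamma)$ be non-zero homogeneous classes whose gradings tend to infinity. Then the square of the spectral invariant of $\sigma_k$, divided by its grading, tends to $\int_Y\lambda\wedge d\lambda$.
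\end{enumerate}

\section{Examples}\label{examples}

\begin{ex}
Let $x,y,z$ be simple geodesics in an embedded one-holed torus, crossing pairwise once, with $x+y+z=0$ in homology. They bound two triangles, on which $\nu=1$ and $\nu=-1$. So $\deg\{x,y,z\}=3-2=1$. The bracket gives
\[
\Delta_1\{x,y,z\}=\{x,\bar x\}+\{y,\bar y\}+\{z,\bar z\}.
\]
The differential $\partial_J$ has the additional term $(w(x)+w(y)+w(z))\,\emptyset$. It counts pairs of pants with three positive ends.
\end{ex}

\begin{ex}
Let $z$ be the commutator in an embedded pair of pants with distinct boundary geodesics $a,b,c$. Again there are three crossings and two triangles, so $\deg\{z\}=1$. The cobracket gives
\[
\Delta_1\{z\}=\{a,\bar a\}+\{b,\bar b\}+\{c,\bar c\}.
\]
Here the additional term $(w(a)+w(b)+w(c))\,\emptyset$ of $\partial_J$ counts once-punctured tori.
\end{ex}

\end{document}
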